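\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\Dt{\partial_t}
\def\eb{\varepsilon}
\def\R{\mathbb R}
\def\divv{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\vk{\varkappa}
\def\UU{\mathcal U}
\def\VV{\mathcal V}
\def\RR{\mathcal R}
\def\BB{\mathcal B}
\def\LL{\mathcal L}
\def\MM{\mathcal M}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Blow up for hyperbolic Navier-Stokes equations]{Finite time blow up for the 3D Navier-Stokes equations with relaxed stress and smooth force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the 3D incompressible Navier-Stokes equations in which the stress obeys the Maxwell-Cattaneo relaxation law (the Jeffrey model). This hyperbolic system dissipates energy. It is shown that, for every viscosity, relaxation time and domain, a smooth compactly supported force can drive the fluid from rest to a singularity in finite time. The velocity and the stress remain arbitrarily small in $C^\beta$, $\beta<1/5$, while the $L^1$-norm of the vorticity tends to infinity. The same singularity can be produced from any smooth solution by a $C^\beta$-small change of the data and a $C^r$-small change of the force. Blow up from rest is also obtained for general smooth memory kernels.
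\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{s1}
Hyperbolic counterparts of the Navier-Stokes equations arise when the flux of momentum is given a time $\eb>0$ to respond to the flow. The simplest of them is the semilinear system
\begin{equation}\label{semi}
\eb\Dt^2u+\Dt u+(u\cdot\nabla)u+\nabla p=\nu\Delta u+g,\qquad\divv u=0,
\end{equation}
see \cite{BNP,PR}. Ilyin, Rykov and Zelik \cite{IRZ} solved it globally in a bounded planar domain when $\eb$ is small in terms of the data, and argued that large solutions should blow up. They traced this to the lack of an energy functional for \eqref{semi}. As a remedy they proposed the Jeffrey model
\begin{equation}\label{J}
\begin{cases}
\Dt u+(u\cdot\nabla)u+\nabla p=\divv\sigma+g,\qquad \divv u=0,\\
\eb\Dt\sigma+\sigma=\nu(\nabla u+\nabla u^T),
\end{cases}
\end{equation}
also known as the linear Maxwell fluid or the Navier-Stokes system with the Cattaneo law. Eliminating the symmetric tensor $\sigma$ gives the quasilinear equation
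\begin{equation}\label{quasi}
(1+\eb\Dt)\bigl(\Dt u+(u\cdot\nabla)u+\nabla p-g\bigr)=\nu\Delta u .
\end{equation}
Under no-slip or periodic boundary conditions, the solutions of \eqref{J} satisfy
\begin{equation}\label{energy}
\frac12\frac d{dt}\Bigl(\|u\|_{L^2}^2+\frac\eb{2\nu}\|\sigma\|^2_{L^2}\Bigr)+\frac1{2\nu}\|\sigma\|_{L^2}^2=(g,u).
\end{equation}
This excludes the mechanism of blow up discussed in \cite{IRZ} and leaves the question whether \eqref{J} has singular solutions at all.

Racke and Saal \cite{RS} proved local well-posedness of \eqref{quasi} in $\R^2$ and $\R^3$ and global existence for small data. Large planar data with small $\eb$ are treated in \cite{CHR,Sch}, and \cite{Sch} also states a continuation criterion of Beale-Kato-Majda type. Singularities are known for compressible relaxed models \cite{Bar,HRW,Zhao}. In the incompressible system, however, plane shear waves solve a linear equation and do not steepen. We are not aware of an earlier singular solution of \eqref{J} with finite energy, smooth data and a smooth force.

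The purpose of this paper is to construct such solutions in dimension three. Let $\eb,\nu>0$ and $\beta<1/5$ be arbitrary, and let $\BB$ be any ball in the domain occupied by the fluid. We find a force $g\in C_c^\infty((0,\infty)\times\BB)$ for which the solution starting from rest is smooth and supported in $\BB$ up to a time $T$, the pair $(u,\sigma)$ is as small as we wish in $C^\beta$, and
$$
\lim_{t\uparrow T}\|\curl u(t)\|_{L^1}=\infty,\qquad\int_0^T\|\curl u(t)\|_{L^1}\,dt=\infty .
$$
The state of rest may be replaced by any smooth solution. If a $C^\beta$-small change of the data is allowed, the additional force may be taken small in any given $C^r$, see Theorem \ref{Th.main}. Thus neither the energy identity nor the smallness of $|u|$ compared with the wave speed $\sqrt{\nu/\eb}$ prevents blow up. The solution even leaves the space $L^2(0,T;H^1)$, which is impossible for $\eb=0$. The force depends on time and is not zero; the unforced problem and the planar problem are not settled here.

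The solution is an infinite sum of waves, each amplified by the previous one. This strategy is due to C\'ordoba and Mart\'inez-Zoroa \cite{CMZ1,CMZ2}. It has led to blow up with forces smooth in space and time for the porous media and Euler equations \cite{ABC1,AB}, and without force for the Euler equations \cite{OAI,ABC2,Zheng}. For the classical Navier-Stokes equations, blow up with a smooth force was announced by OpenAI, see \cite{LR}. These results do not transfer to \eqref{J}, because $\divv\sigma$ belongs to the principal part and cannot be put into a smooth force.

In the Euler equations a short wave is carried by the fluid and stays in the shear that amplifies it. In \eqref{J} it runs through the fluid, and a wave crossing its predecessor at a fixed angle sees a rapidly alternating shear. We therefore let consecutive waves travel almost in parallel. The predecessor has amplitude $\tau$ and wavelength $\tau^5$, and the angle is of order $\tau^2$. At these scales its quadratic correction enters the equations for the new wave at leading order. The curvature of the sphere of directions allows us to make this correction transversal to the main polarization. The focusing and the amplitude of the new wave are then governed by two Hill equations. We choose the wave profile so that the first one has a positive periodic solution and the second one is unstable. This gives exponential growth without caustics.

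Several ingredients have known counterparts. The polarization equation is a variant of the one in \cite{FV,LH}, and strong oscillations on linearly degenerate fields were studied in \cite{CGM}. As in \cite{OAI,ABC2}, the growth comes from a strong shear combined with a weak feedback from the older flow. Smoothing after every step and a slowly increasing order of accuracy are also used in \cite{ABC2}.

Section \ref{s2} introduces the rays and analyses the model system of ODEs. The main theorem is stated and proved in Section \ref{s3}. Its consequences for initial boundary value problems are drawn in Section \ref{s4}. Section \ref{s5} treats general memory kernels and comments on what remains open.

\section{Preliminaries}\label{s2}
Measuring $t$, $x$, $u$ and $(\sigma,p)$ in the units $\eb$, $\sqrt{\eb\nu}$, $\sqrt{\nu/\eb}$ and $\nu/\eb$, we may assume in the proofs that $\eb=\nu=1$. We write $(\nabla U)_{ij}=\partial_jU_i$. The norms $C^j$ with integer $j$ involve derivatives in both $t$ and $x$, whereas H\"older norms are taken in $x$ only.

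Fix a divergence free field $\bar u\in C_c^\infty(\R\times\R^3)$. By a \emph{perturbation} we mean a smooth compactly supported triple $\UU=(\eta,v,q)$ on a half-space $(-\infty,t_1]\times\R^3$ with
\begin{equation}\label{rel}
\divv\eta=0,\qquad v=\Dt\eta+\eta .
\end{equation}
Its residual is
$$
\RR(\UU)=\Dt v+(\bar u\cdot\nabla)v+(v\cdot\nabla)\bar u+(v\cdot\nabla)v+\nabla q-\Delta\eta .
$$
Wherever $(\bar u,\bar\sigma,\bar p)$ solves \eqref{J} with a force $\bar g$, the triple
\begin{equation}\label{sum}
u=\bar u+v,\qquad\sigma=\bar\sigma+\nabla\eta+\nabla\eta^T,\qquad p=\bar p+q
\end{equation}
solves \eqref{J} with the force $\bar g+\RR(\UU)$.

For a divergence free field $U$ and $k\in\R^3\setminus\{0\}$ we set
\begin{gather*}
H(t,x,k)=\tfrac12U\cdot k+\sqrt{|k|^2+\tfrac14(U\cdot k)^2},\\
\tilde H=H-U\cdot k,\qquad\vk=\frac H{H+\tilde H}\in(0,1).
\end{gather*}
Then $H\tilde H=|k|^2$, the derivative of $H$ with respect to $U\cdot k$ equals $\vk$, and
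\begin{equation}\label{Hk}
H_k=\frac{HU+2k}{H+\tilde H},\qquad H_{kk}\ell\cdot\ell\ge\frac{2|\ell|^2}{H+\tilde H}\quad\text{for }\ell\perp k .
\end{equation}
The inequality holds because $H_{kk}$ is the Hessian of the norm associated with the matrix $\mathrm{Id}+\frac14U\otimes U\ge\mathrm{Id}$. A \emph{ray} of $U$ is a solution of
\begin{equation}\label{ray}
\dot x=H_k,\qquad\dot k=-H_x=-\vk(\nabla U)^Tk .
\end{equation}
Let $\Psi(t,s)$ be the propagator of the linearization of \eqref{ray} along a ray. Given an initial time $t_0$ and a symmetric matrix $Q_0$, we denote by $X(t)$ the $x$-block of $\Psi(t,t_0)\binom{\mathrm{Id}}{Q_0}$. Invertibility of $X(t)$ means that a phase with initial Hessian $Q_0$ has no caustic on the ray. Finally, $S(t,s)$ is the propagator of the \emph{polarization equation}
\begin{equation}\label{pol}
\dot b=\MM b:=-\vk(\nabla U)b+2\vk\frac{k\cdot(\nabla U)b}{|k|^2}\,k .
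\end{equation}
This equation conserves $k\cdot b$. We write $S_\perp(t,s)$ for the restriction of $S(t,s)$ to the plane $k(s)^\perp$.

The following form of continuous dependence avoids exponential losses.

\begin{lemma}\label{Lem.ode}
Let $\Lambda\ge2$ and let the time interval have length at most $\Lambda$.

1) Suppose that the propagator of $\dot b=M(t)b$ satisfies $|S(t,s)|\le\Lambda e^{\gamma(t-s)}$ for $s\le t$, and that $|\tilde M-M|\le\iota\le\Lambda^{-3}$. Then
$$
|\tilde S(t,s)-S(t,s)|\le\Lambda^4\iota\, e^{\gamma(t-s)},\qquad s\le t.
$$

2) Let $z(t)$ solve $\dot z=F(t,z)$, and let its linearized propagator satisfy $|\Psi(t,s)|\le\Lambda$ for all $s,t$. Suppose that, for $|z-z(t)|\le1/\Lambda$,
$$
|\partial_z^2F|\le\Lambda,\qquad|\tilde F-F|+|\partial_z(\tilde F-F)|\le\iota\le\Lambda^{-12}.
$$
Then a trajectory $\tilde z$ of $\tilde F$ which is $\iota$-close to $z$ at one moment exists on the whole interval, and $|\tilde z-z|\le\Lambda^4\iota$, $|\tilde\Psi-\Psi|\le\Lambda^{10}\iota$.
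\end{lemma}
\begin{proof}
By Duhamel's formula, $N=\sup e^{-\gamma(t-s)}|\tilde S(t,s)|$ satisfies $N\le\Lambda+\Lambda^2\iota N$. Hence $N\le2\Lambda$, and the same formula gives 1). In 2) we have
$$
|\tilde z-z|\le\Lambda\iota+\Lambda^2\bigl(\iota+\Lambda\sup|\tilde z-z|^2\bigr),
$$
so the first bound follows by continuity. The two linearizations then differ by at most $\Lambda^6\iota$, and we apply 1) with $\gamma=0$ in both directions of time.
\end{proof}

We turn to the model to which \eqref{ray} and \eqref{pol} will be reduced. It depends on a profile $f(\theta)$ and a constant $c_*$. The time is $s$, the position is $z=(\theta,z_1,z_2)$, the momentum is $\xi=(\xi_0,\xi_1,\xi_2)$ with $\xi_0>0$, and the Hamiltonian is
\begin{equation}\label{modelH}
\mathcal H=\frac{\xi_1^2}{2\xi_0}+\xi_1\Bigl(sf(\theta)-\frac12f(\theta)^2+c_*\Bigr)+\xi_2f(\theta).
\end{equation}
The model polarization $(a_1,a_2)$ solves
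\begin{equation}\label{modelP}
\frac{da_1}{ds}=\omega(s-f)f'+a_2,\qquad\frac{da_2}{ds}=\omega f',\qquad\omega=\frac{\xi_1a_1+\xi_2a_2}{\xi_0}.
\end{equation}
We keep the letters $\Psi$, $X$ and $S$ for the corresponding objects of the model. The profile is obtained from the next lemma.

\begin{lemma}\label{Lem.hill}
There are smooth $2$-periodic functions $h$ and $\alpha>0$ with $\alpha'=2h(1+h')$ such that the equation
\begin{equation}\label{hill}
(\alpha\psi')'=\mu(1+h')\psi
\end{equation}
has a positive $2$-periodic solution for $\mu=4$, and has a monodromy matrix with trace less than $-2$ for $\mu=-2$.
\end{lemma}
\begin{proof}
With $\psi_1=\alpha\psi'-\mu h\psi$, equation \eqref{hill} becomes the trace free system
\begin{equation}\label{hill1}
\psi'=\frac{\psi_1+\mu h\psi}\alpha,\qquad\psi_1'=\mu\psi-\mu h\,\frac{\psi_1+\mu h\psi}\alpha,
\end{equation}
which makes sense for bounded $h$. We first take a constant $\alpha=\alpha_0$ and
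$$
h(s)=\tfrac75-s\ \text{ on }(0,1),\qquad h(s)=\tfrac35-s\ \text{ on }(1,2).
$$
Note that $h^2$ is continuous, $h^2\le\frac{49}{25}$ and $(h^2)'=-2h$. A solution $\psi$ is linear between the integers, and $\alpha_0\psi'$ jumps by $\frac{14}5\mu\psi$ at $s=0$ and by $-\frac45\mu\psi$ at $s=1$. Multiplying the four corresponding matrices, we find the trace of the monodromy:
$$
2+\frac{4\mu}{\alpha_0}-\frac{56}{25}\,\frac{\mu^2}{\alpha_0^2}.
$$
For $\mu=4$ it crosses the value $2$ transversally at $\alpha_0=\frac{56}{25}$. The jump conditions give $7\psi(0)=2\psi(1)$ for a periodic solution, so a nontrivial one has no zeros. For $\mu=-2$ and the same $\alpha_0$ the trace is $-\frac{47}{14}$.

Now let the subscript $\iota$ denote convolution with a nonnegative mollifier of width $\iota$. We use $h_\iota$ in place of $h$ and put $\alpha=\alpha_0+(h_\iota)^2-(h^2)_\iota$. Then $\alpha'=2h_\iota(1+h_\iota')$ and $\alpha\ge\alpha_0-\frac{49}{25}$. As $\iota\to0$, the coefficients of \eqref{hill1} converge in $L^1(0,2)$, uniformly for $\alpha_0$ near $\frac{56}{25}$. Hence the fundamental matrices converge uniformly. We can therefore choose $\alpha_0=\alpha_0(\iota)\to\frac{56}{25}$ so that the trace for $\mu=4$ is exactly $2$. There is then a periodic solution with initial vector of length one. Along a subsequence it converges uniformly to a nontrivial periodic solution of the limit system, so it has no zeros for small $\iota$. The trace for $\mu=-2$ tends to $-\frac{47}{14}$.
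\end{proof}

\begin{lemma}\label{Lem.model}
There are a smooth nonconstant function $f=f_\infty$ with periodic derivative and constants $C,\gamma_0>0$ with the following property. For every $c_*$, the Hamiltonian \eqref{modelH} has a trajectory with $z(0)=0$,
$$
\theta(s)=-\frac12\int_0^s\alpha^2,\qquad\xi(s)=\bigl(1/\alpha(s),1,0\bigr),
$$
along which, for $s,s'\ge0$,

1) $|\Psi(s,s')|\le C(1+|s-s'|)^3$;

2) $|X(s)^{-1}|\le C(1+s)$ for a fixed diagonal matrix $Q_0$;

3) $|S(s,s')|\le Ce^{\gamma_0(s-s')}$ if $s'\le s$, and $|S(s,0)|\ge C^{-1}e^{\gamma_0s}$.
\end{lemma}
\begin{proof}
Define $f$ by $f(\theta(s))=s+h(s)$, $s\in\R$. Then
\begin{equation}\label{fprime}
\alpha^2f'(\theta(s))=-2(1+h'),
\end{equation}
so $f'$ is periodic. For $\xi_1=1$, $\xi_2=0$ and $\alpha=1/\xi_0$, the equations for $(\theta,\xi_0)$ read
\begin{equation}\label{plane}
\theta'=-\tfrac12\alpha^2,\qquad\alpha'=\alpha^2(s-f)f'.
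\end{equation}
They hold by \eqref{fprime} and Lemma \ref{Lem.hill}, and $z_1,z_2$ are found by integration.

Every solution of \eqref{plane} satisfies $(\alpha+2sf-f^2)'=2f$. Let $(\delta\theta,\delta\alpha)$ solve the linearization of \eqref{plane} and write $\delta\theta=\alpha^2\psi$. From $\delta\theta'=-\alpha\,\delta\alpha$ we get
$$
\alpha\psi'=-\delta\alpha-2\alpha'\psi=-\delta(\alpha+2sf-f^2).
$$
Consequently $(\alpha\psi')'=-2f'\alpha^2\psi$, which is \eqref{hill} with $\mu=4$. Its monodromy is unipotent, so its propagator grows at most linearly.

The second derivatives of $\mathcal H$ in $(z,\xi)$ are periodic along the trajectory, because they involve $f$ only through $f'$, $f''$ and $s-f=-h$. In the full linearized system, $\delta\xi_1$ and $\delta\xi_2$ are constant and act as sources for $(\delta\theta,\delta\xi_0)$, while $\delta z_1$ and $\delta z_2$ are obtained by one more integration. This proves 1). Choose $Q_0=\operatorname{diag}(q_0,0,0)$ so that the first column of $X$ corresponds to the positive periodic solution $\psi$. Then $X$ is triangular with diagonal $(\mathrm{const}\cdot\alpha^2\psi,1,1)$. Its other nonzero entries lie in the first column and grow at most linearly. This proves 2).

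Finally, put $a_1=\alpha\psi$ in \eqref{modelP}. By \eqref{plane}, the system becomes $\alpha\psi'=a_2$, $a_2'=\alpha^2f'\psi$. This is \eqref{hill} with $\mu=-2$, and 3) follows from Floquet's theorem.
\end{proof}

\begin{remark}
If the term $-\frac12f^2$ is removed from the model, the last system has the solution $\psi=s$ for every profile. This is why the quadratic correction to the wave is retained below.
\end{remark}

\section{Blow up in finite time}\label{s3}
We can now state the main result precisely.

\begin{theorem}\label{Th.main}
Let $\eb,\nu>0$, let $\Omega\subset\R^3$ be open and let $(\bar u,\bar\sigma,\bar p)$ be a smooth solution of \eqref{J} in $[0,\bar T]\times\Omega$ with a force $\bar g$. Fix an open ball $\BB\Subset\Omega$, an integer $r\ge0$, an exponent $\beta\in(0,\frac15)$ and $\delta>0$. Then there exist a time $0<T<\min\{\delta,\bar T\}$, a field $g_1\in C_c^\infty(\R\times\BB)$ and a smooth solution $(u,\sigma,p)$ of \eqref{J} in $[0,T)\times\Omega$ with the force $\bar g+g_1$, which coincides with $(\bar u,\bar\sigma,\bar p)$ outside a compact subset of $\BB$ and satisfies
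\begin{gather}
\sup_{0\le t<T}\bigl(\|u(t)-\bar u(t)\|_{C^\beta}+\|\sigma(t)-\bar\sigma(t)\|_{C^\beta}\bigr)\le\delta,\label{small}\\
\lim_{t\uparrow T}\|\curl u(t)\|_{L^1(\BB)}=\infty,\qquad\int_0^T\|\curl u(t)\|_{L^1(\BB)}\,dt=\infty.\label{blow}
\end{gather}
Moreover, either one of the following properties can be arranged:

{\rm(A)} $g_1$ vanishes and the two solutions coincide up to some positive time;

{\rm(B)} $\|g_1\|_{C^r([0,T]\times\Omega)}\le\delta$.
\end{theorem}

Only the values of $\bar u$ on $[0,\bar T]\times\BB$ matter. We write $\bar u$ as a curl on a slightly larger ball, extend the potential smoothly in time and cut it off. Thus we may assume that $\bar u$ is as in Section \ref{s2}.

Fix a nonnegative mollifier $\rho(t,x)$ of integral one supported in $\{0<t<1,\ |x|<1\}$. Convolution with it uses only past values. Let $c_j$ be the largest $L^1$-norm of its derivatives of order at most $j$. The proof is an induction over the following objects.

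\begin{definition}\label{Def.stage}
A \emph{stage} of size $P\ge2$ consists of an interval $I=[t_0,t_1]$ with $P^{-1}\le|I|\le1$, a perturbation $\UU=(\eta,v,q)$ defined for $t\le t_1$, a ray $(x(t),k(t))$, $t\in I$, of $U=\bar u+v$, and a number $\gamma\ge0$ such that, for $s,t\in I$,
\begin{itemize}
\item[(S1)] $\|\UU\|_{C^j}\le c_jP^{j+1}$ for all $j\ge0$;
\item[(S2)] $P^{-1}\le|k(t)|\le P$ and $|\Psi(t,s)|\le P$;
\item[(S3)] $|X(t)^{-1}|\le P$ for some symmetric $Q_0$ with $|Q_0|\le P$;
\item[(S4)] $|S_\perp(t,s)|\le Pe^{\gamma(t-s)}$ if $s\le t$, and $|S_\perp(t_1,t_0)|\ge P^{-1}e^{\gamma|I|}$.
\end{itemize}
The stage is \emph{amplifying} if $\gamma|I|\ge(\log P)^2$. Its \emph{carrier} is the union of the curve $x(I)$ and the spatial projection of the support of $\UU$.
\end{definition}

\begin{proposition}\label{Prop.step}
For every integer $r\ge6$ there is a number $P_*(r)$, depending only on $r$ and $\bar u$, with the following property. For every stage of size $P\ge P_*(r)$ there is an amplifying stage, marked by the subscript $+$, of size $P_+\ge P^2$ such that the following holds on its domain of definition.
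\begin{itemize}
\item[(a)] $I_+$ lies in the interior of the right half of $I$. The new carrier lies within distance $2/P$ of the old one. If $\UU=0$ for $t\le t_-$, where $t_-\le t_0$, then the same is true of $\UU_+$.
\item[(b)] $\|\UU_+-\UU\|_{C^r}\le1/P$ on $\{t\le t_0\}$. At every time, the $C^{1/5-1/r}$-norms of $v_+-v$ and $\nabla(\eta_+-\eta)$ are at most $1/P$.
\item[(c)] $\|\RR(\UU_+)-\RR(\UU)\|_{C^r}\le1/P$ on the right half of $I$. If the old stage is amplifying, this holds at all times.
\item[(d)] If $t\in I_+$ and a smooth field $\tilde v$ satisfies $|\tilde v-v_+(t)|\le2/P_+$ on $\R^3$, then $\|\curl\tilde v\|_{L^1}\ge P/|I_+|$.
\end{itemize}
\end{proposition}

Steps 1--5 below prove the proposition, and Step 6 deduces the theorem.

Throughout Steps 1--5, $a\lesssim b$ means $a\le P^Cb$, where $C$ depends only on $r$, on $\bar u$ and on the order of the derivatives involved. We write $F=O(b)$ if $F$ and each of its derivatives are $\lesssim b$ in absolute value, and call $F$ \emph{moderate} if $F=O(1)$. By (S1), the field $U$ is moderate, uniformly over all stages. The exponents $C$ never depend on the small parameter $\tau$ introduced in Step 3, and only finitely many of them are used. The parameters are chosen in the order
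\begin{equation}\label{order}
\tau=P^{-m},\qquad P_+=\tau^{-m_+},\qquad P\ge P_*(r),
\end{equation}
where first $m=m(r)$, then $m_+=m_+(r)$ and finally $P_*(r)$ is taken large. In particular, $\tau^{1/r}$ absorbs every factor $P^C$ that occurs.

\subsection*{Step 1. Phases and transport}
The upper bound in (S4) extends to the full propagator:
\begin{equation}\label{Sfull}
|S(t,s)|\lesssim e^{\gamma(t-s)},\qquad s\le t .
\end{equation}
Indeed, $k\cdot b$ is constant, and $b-(k\cdot b)k/|k|^2$ solves \eqref{pol} with a source which is orthogonal to $k$ and is $\lesssim|k\cdot b|$.

Let $(x_1,k_1)$ be the position of the ray at time $t_1$. Consider all rays whose endpoint at $t_1$ is within distance $\varrho=P^{-C}$ of $(x_1,k_1)$. If $C$ is large, Lemma \ref{Lem.ode} shows that they exist on $I$, stay within distance $1/(2P)$ of the given ray, and satisfy $|\Psi|\lesssim1$ and \eqref{Sfull}. A higher derivative of the ray with respect to its endpoint solves the linearized equation, with a source that is a polynomial in the lower derivatives. By induction, the rays are moderate functions of the time and the endpoint. In the same way, Duhamel's formula shows that all derivatives of $S(t,s)$ with respect to the endpoint satisfy \eqref{Sfull}.

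Since $\Psi$ is symplectic, by (S3) it maps the graph of $Q_0$ at time $t_0$ to the graph of a symmetric matrix $Q_1$ at time $t_1$, and $|Q_1|\lesssim1$. Take a vector $k_2$ and a symmetric matrix $Q$ with
\begin{equation}\label{free}
|k_2-k_1|\le\varrho/2,\qquad|Q-Q_1|\le\varrho,
\end{equation}
and set
$$
\varphi(t_1,x)=k_2\cdot(x-x_1)+\tfrac12Q(x-x_1)\cdot(x-x_1)
$$
on the ball $|x-x_1|<\varrho_1:=\varrho/(2|Q_1|+4)$. Follow backwards the rays ending at $(x,\nabla\varphi(t_1,x))$. The derivative of their position at time $t$ with respect to $x$ differs from $X(t)X(t_1)^{-1}$ by $\lesssim\varrho$. After decreasing $\varrho$, the position map is therefore a diffeomorphism of the ball onto its image, with moderate inverse. The rays sweep out a tube; the one ending at $x_1$ will be called central. The method of characteristics gives a moderate solution of
$$
\Dt\varphi+H(t,x,\nabla\varphi)=0
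$$
in this tube. It is constant along the rays because $H$ is homogeneous of degree one. From now on $k=\nabla\varphi$, the functions $H$, $\tilde H$, $\vk$, $\MM$ are evaluated at this $k$, and
$$
\VV=H_k(t,x,\nabla\varphi),\qquad\dot F=\Dt F+(\VV\cdot\nabla)F .
$$

Introduce the weight $G(t)=e^{\gamma(t-t_1)}\le1$ and the operator
\begin{equation}\label{L}
\LL Y=\dot Y+\vk(\nabla U)Y+cY,\qquad c=\frac12\Bigl(\divv\VV-\frac{\dot\vk}\vk\Bigr)+1-\vk .
\end{equation}
The integral of $\divv\VV$ along a ray is the logarithm of the Jacobian of the position map, and $\vk\gtrsim1$. Hence the function $\Lambda=\exp\int_t^{t_1}c$, with the integral taken along the rays, is moderate together with $1/\Lambda$.

For a given field $F$, consider the problem
\begin{equation}\label{transport}
\LL Y-F\parallel k,\qquad Y\perp k,\qquad Y|_{t=t_0}=0 .
\end{equation}
It is equivalent to $\dot Y=\MM Y-cY+F_\perp$ with zero data, where $F_\perp$ is the projection of $F$ onto $k^\perp$. Along each ray its unique solution is
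$$
Y(t)=\int_{t_0}^t\frac{\Lambda(t)}{\Lambda(s)}S(t,s)F_\perp(s)\,ds .
$$
We differentiate this formula with respect to the endpoint and use the equation for the time derivatives. By \eqref{Sfull},
\begin{equation}\label{TG}
F=O(G)\quad\Longrightarrow\quad Y=O(G).
\end{equation}

\subsection*{Step 2. Choice of the phase and of the amplitude}
By (S4) there is a unit vector $b_0$, orthogonal to the initial covector of the given ray, with $|S(t_1,t_0)b_0|\ge P^{-1}e^{\gamma|I|}$. On each of the nearby rays let $b$ solve \eqref{pol}, where $b(t_0)$ is the projection of $e^{-\gamma|I|}b_0$ onto $k(t_0)^\perp$. Denote $b(t_1)$, as a function of the endpoint, by $\mathbf b(x,k)$. This function is moderate, is orthogonal to $k$ and does not depend on $k_2$ and $Q$. We take $\varrho$ so small that $|\mathbf b|\ge1/(2P)$.

In the tube put $A=\chi\Lambda b$. Here $\chi$ is a moderate cut-off function which is constant along the rays, equals one near the central ray and vanishes near the lateral boundary. Let $B$ solve \eqref{transport} with $F=-\vk(A\cdot\nabla)A$. Then $A\perp k$, $\LL A\parallel k$ and $A,B=O(G)$. We need lower bounds on the central ray for
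\begin{gather*}
\Theta=\det\bigl(k,A,\dot A-(A\cdot\nabla)\VV\bigr),\\
\Sigma=\det(k,A,B),\qquad\Gamma=\det\bigl(k,A,(A\cdot\nabla)A\bigr).
\end{gather*}

Near $x_1$ we have $A(t_1,x)=\mathbf b(x,\nabla\varphi(t_1,x))$. Therefore, at the point $(t_1,x_1)$,
\begin{equation}\label{affine}
\begin{aligned}
\Gamma&=\Gamma_0+(k_2\times\mathbf b)\cdot(\partial_k\mathbf b)Q\mathbf b,\\
\Theta&=\Theta_0-(k_2\times\mathbf b)\cdot H_{kk}Q\mathbf b,
\end{aligned}
\end{equation}
where $\Gamma_0$ and $\Theta_0$ do not depend on $Q$. Note that the term $-cA$ in $\dot A$ drops out of the determinant.

Consider, for $x=x_1$, the orthonormal frame $n=k/|k|$, $e_1=\mathbf b/|\mathbf b|$, $e_2=n\times e_1$ and the form $\varpi=e_2\cdot d_ke_1$. We have
$$
d\varpi=(e_2\cdot dn)\wedge(e_1\cdot dn),
$$
which is, up to sign, the pull-back of the area form of the unit sphere. Apply the Stokes theorem to the cap of the sphere $|k|=|k_1|$ with center $k_1$ and angular radius $\varrho/(4P)$. It gives a point $k_2$ on the boundary of the cap at which $|\varpi|\gtrsim1$. We fix this $k_2$ and note that $(k_2\times\mathbf b)\cdot d_k\mathbf b=|k_2||\mathbf b|^2\varpi$.

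A functional $Q\mapsto\ell\cdot Q\mathbf b$ on symmetric matrices has norm comparable to $|\ell||\mathbf b|$. By the choice of $k_2$ and by \eqref{Hk}, both affine functions \eqref{affine} thus have gradients $\gtrsim1$. For large $C$, each of them is smaller than $P^{-C}$ in absolute value on less than half of the ball $|Q-Q_1|\le\varrho$. So we can fix $Q$ satisfying \eqref{free} such that $|\Gamma|,|\Theta|\gtrsim1$ at $(t_1,x_1)$. Since $\Gamma$ and $\Theta$ are moderate, these bounds persist on the central ray for $t\in[t_1-d,t_1]$, where $1\lesssim d\le|I|/4$.

The equations for $k$, $A$ and $B$ give
$$
\dot\Sigma=-\vk(\divv U)\Sigma-2c\Sigma-\vk\Gamma,\quad\text{that is,}\quad(\Lambda^{-2}\Sigma)^{\textstyle\cdot}=-\vk\Lambda^{-2}\Gamma .
$$
The right-hand side has constant sign and is $\gtrsim1$ in absolute value on $[t_1-d,t_1]$. Hence
\begin{equation}\label{nondeg}
|\Sigma|\gtrsim1,\qquad|\Theta|\gtrsim1
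\end{equation}
at one of the two moments $t_1-\frac23d$ and $t_1-\frac13d$. Call this moment $t_*$. The subscript $*$ will indicate values at the corresponding point $(t_*,x_*)$ of the central ray. Note that $|A_*|\gtrsim1$.

We now normalize. Replacing $(A,B)$ by $(\mu A,\mu^2B)$ with $\mu=-\Theta_*/(2\Sigma_*)$, we achieve $2\Sigma_*=-\Theta_*$. Let $y_1$ and $y_2$ be the functions which are constant along the rays and are given at time $t_*$ by
$$
y_1=\frac{(k_*\times A_*)\cdot(x-x_*)}{\vk_*\Theta_*},\qquad y_2=\frac{A_*\cdot(x-x_*)}{\vk_*|A_*|^2}.
$$
Keeping them fixed, we multiply $\varphi$ by a positive constant so that $H_{kk}\nabla y_1\cdot\nabla y_1=1$ at $(t_*,x_*)$. This is possible because $H_{kk}$ is homogeneous of degree $-1$, and it does not affect $\VV$, $\vk$, $\LL$, $A$ or $B$. By \eqref{Hk} and \eqref{nondeg}, both normalizing factors and their inverses are $\lesssim1$ in absolute value.

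Put $y_0=\varphi$. Then $(t,y_0,y_1,y_2)$ are moderate coordinates with moderate inverse in a $P^{-C}$-neighbourhood of the central ray $\{y=0\}$. For a vector $F$ write $F^{(i)}=F\cdot\nabla y_i$. Since $(\nabla y_i)^{\textstyle\cdot}=-(\nabla\VV)^T\nabla y_i$, we have at $(t_*,x_*)$
\begin{equation}\label{normal}
\begin{gathered}
A^{(0)}=A^{(1)}=0,\qquad\vk A^{(2)}=1,\qquad\vk B^{(1)}=-\tfrac12,\\
\vk(A^{(1)})^{\textstyle\cdot}=\vk\bigl((\MM-\nabla\VV)A\bigr)^{(1)}=1,\qquad H_{kk}\nabla y_1\cdot\nabla y_1=1 .
\end{gathered}
\end{equation}

\subsection*{Step 3. The wave}
Let $f$ be a moderate periodic function with zero mean and with period between $1$ and $P^C$, which coincides with the function $f_\infty$ of Lemma \ref{Lem.model} on $[\theta(P)-1,1]$. To obtain it, cut $f_\infty$ off, subtract a translate with disjoint support, and extend periodically. A \emph{profile} is a function of $(t,x,\theta)$ with the same period in $\theta$. We write $\langle\cdot\rangle$ for the mean in $\theta$ and $\partial_\theta^{-1}$ for the primitive with zero mean. On profiles, $\Dt$ and $\nabla$ act at fixed $\theta$.

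Let $0<\tau<1$ and $\lambda=\tau^{-5}$. For profiles $Y\perp k$ and $\Pi$ with zero means, supported in the support of $\chi$, we put
\begin{equation}\label{ansatz}
\begin{gathered}
\zeta=\tau\lambda^{-2}\curl\bigl[\Xi(t,x,\lambda\varphi)\bigr],\qquad\Xi=\frac{k\times\partial_\theta^{-2}Y}{H|k|^2},\\
w=\Dt\zeta+\zeta,\qquad\pi=\tau\lambda^{-1}\Pi(t,x,\lambda\varphi).
\end{gathered}
\end{equation}
Then $\zeta$ and $w$ are the values at $\theta=\lambda\varphi$ of the profiles $\tau\lambda^{-1}Z$ and $\tau V$, where
\begin{equation}\label{ZV}
Z=-H^{-1}\partial_\theta^{-1}Y+\lambda^{-1}\curl\Xi,\qquad V=-HZ_\theta+\lambda^{-1}(\Dt Z+Z).
\end{equation}
The operators $\nabla+\lambda k\partial_\theta$ and $\Dt-\lambda H\partial_\theta$ commute, so $\divv V+\lambda k\cdot V_\theta=0$ for all $\theta$. Since $\langle V\rangle=0$, this means that
\begin{equation}\label{kV}
k\cdot V=-\lambda^{-1}\partial_\theta^{-1}\divv V .
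\end{equation}
Consequently $(w\cdot\nabla)w$ has the profile $\tau^2\mathcal N(V)$ with
$$
\mathcal N(V)=(V\cdot\nabla)V-(\partial_\theta^{-1}\divv V)V_\theta .
$$

Adding $(\zeta,w,\pi)$ to $\UU$ changes the residual by
$$
D_tw+(\nabla U)w+(w\cdot\nabla)w+\nabla\pi-\Delta\zeta,\qquad D_t=\Dt+U\cdot\nabla .
$$
Let $\tau E$ be the profile of this expression. The terms of order $\lambda$ in $E$ add up to $\lambda(H\tilde H-|k|^2)Z_{\theta\theta}=0$. The terms of order one that are linear in $Z$ are
$$
-D_t(HZ_\theta)-\tilde H(\Dt+1)Z_\theta-H(\nabla U)Z_\theta-(2k\cdot\nabla+\divv k)Z_\theta .
$$
By \eqref{Hk}, their sum is
\begin{equation}\label{lin}
-(H+\tilde H)\Bigl(\dot Z_\theta+\vk(\nabla U)Z_\theta+\Bigl(\frac{D_tH+\divv k}{H+\tilde H}+1-\vk\Bigr)Z_\theta\Bigr).
\end{equation}
The function $H^2/\vk=H^2+|k|^2$ satisfies $(H^2/\vk)\VV=H^2U+2Hk$. Together with $\Dt k=-\nabla H$, this gives
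$$
\Dt(H^2/\vk)+\divv\bigl((H^2/\vk)\VV\bigr)=2H(D_tH+\divv k).
$$
Hence the scalar coefficient of $Z_\theta$ inside the bracket in \eqref{lin} equals $c+\dot H/H$, and \eqref{lin} equals $\vk^{-1}\LL(-HZ_\theta)$. Using \eqref{ZV}, we arrive at
\begin{equation}\label{E}
E=\vk^{-1}\LL Y+k\Pi_\theta+\tau\mathcal N(Y)+\tau^5\mathcal E_\tau(Y,\Pi).
\end{equation}
Here $\mathcal E_\tau$ is a polynomial in $\tau$. Its coefficients are sums of linear and quadratic expressions in $Y$, $\Pi$ and their derivatives and $\theta$-primitives, multiplied by moderate functions of $(t,x)$. All linear terms of $E$ have zero mean, so
\begin{equation}\label{mean}
\langle E\rangle=\tau\langle\mathcal N(V)\rangle .
\end{equation}

We take $(Y,\Pi)=\sum_{j=0}^{5r}\tau^j(Y_j,\Pi_j)$ with $Y_0=Af(\theta)$. The coefficient of $\tau^j$ in \eqref{E} is $\vk^{-1}\LL Y_j+k\partial_\theta\Pi_j+F_j$, where $F_0=0$, $F_1=\mathcal N(Y_0)$, and $F_j$ involves only terms with smaller indices. For $j\ge1$ let $Y_j$ solve \eqref{transport} with $F=-\vk(F_j-\langle F_j\rangle)$, with $\theta$ as a parameter. For every $j\ge0$ the vector $\vk^{-1}\LL Y_j+F_j-\langle F_j\rangle$ is then parallel to $k$ and has zero mean, and we choose $\Pi_j$ to cancel it. By \eqref{TG} and $G^2\le G$, all $Y_j$ and $\Pi_j$ are $O(G)$. They have zero mean, do not depend on $\tau$ and are supported in the support of $\chi$. Thus
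\begin{equation}\label{Esmall}
\tau(E-\langle E\rangle)=O(\tau^{5r+2}),\qquad\tau\langle E\rangle=O(\tau^2).
\end{equation}

Since $\mathcal N(Y_0)=f^2(A\cdot\nabla)A-f'(\partial_\theta^{-1}f)(\divv A)A$, uniqueness in \eqref{transport} gives $Y_1=(f^2-\langle f^2\rangle)B+\mu_1A$ with a moderate scalar profile $\mu_1$. The profile $W=\tau V$ of $w$ therefore satisfies
\begin{equation}\label{W}
\begin{gathered}
W=\tau fA+\tau^2\bigl((f^2-\langle f^2\rangle)B+\mu_1A\bigr)+O(\tau^3),\\
W^{(0)}=O(\tau^6),
\end{gathered}
\end{equation}
where the second relation follows from \eqref{kV}.

Finally, we multiply $Y$ and $\Pi$ by a moderate function of $t$ that vanishes near $t_0$ and equals one on the right half of $I$. We define $(\zeta,w,\pi)$ by \eqref{ansatz} with these truncated profiles and extend it by zero. Relations \eqref{Esmall} and \eqref{W} remain true on the right half of $I$. On the left half, \eqref{E} gives $E=O(G)$.

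\subsection*{Step 4. Smoothing and estimates}
Let $\tilde\UU=\UU+(\zeta,w,\pi)$. After the substitution $\theta=\lambda\varphi$, each derivative of a profile costs a factor $\lesssim\tau^{-5}$. There is no such loss for $\langle E\rangle$, which does not depend on $\theta$. Hence
\begin{equation}\label{res}
\|\RR(\tilde\UU)-\RR(\UU)\|_{C^r}\lesssim
\begin{cases}
\tau^2&\text{on the right half of }I,\\
\tau^{-5r}e^{-\gamma|I|/2}&\text{on the left half of }I.
\end{cases}
\end{equation}
For an amplifying stage $e^{-\gamma|I|/2}\le P^{-(\log P)/2}$, so the second line is at most $\tau^2$ when $P_*(r)$ is large.

Set $I_+=[t_*,t_*+\tau P]$. Let $\UU_+$ be the convolution of $\tilde\UU$ with $P_+^4\rho(P_+t,P_+x)$, restricted to $t\le t_*+\tau P$. Convolution preserves \eqref{rel}. We have $\|\tilde\UU\|_{C^{r+3}}\le\lambda^{r+4}$. Therefore, for large $m_+$, condition (S1) holds for $\UU_+$ and $P_+$, and
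\begin{equation}\label{moll}
\|\UU_+-\tilde\UU\|_{C^{r+2}}+\|\RR(\UU_+)-\RR(\tilde\UU)\|_{C^r}\le C\lambda^{2r+8}P_+^{-1}\le\tau^6 .
\end{equation}
This and \eqref{res} prove (c). The fields $w$ and $\nabla\zeta$ are $\lesssim\tau$ and their gradients are $\lesssim\tau^{-4}$. By interpolation, their $C^{1/5-1/r}$-norms are $\lesssim\tau^{5/r}$. Since the wave vanishes for $t\le t_0$, we obtain (b). Property (a) follows from the construction, given that the new ray will be chosen inside the tube.

To prove (d), fix $t\in I_+$ and use the test field $\Phi=f'(\lambda\varphi)\,k\times A$. By \eqref{W},
$$
|\curl w-\tau^{-4}\Phi|\lesssim\tau^{-3},\qquad|\Phi|\lesssim1,\qquad|\curl\Phi|\lesssim\tau^{-5}.
$$
Moreover $\|\Phi\|_{L^2}\gtrsim1$, since $\langle(f')^2\rangle\gtrsim1$ and $|k\times A|\gtrsim1$ on a cube $|y_i|\le P^{-C}$, which contains many periods of the wave. We may assume that $|\tilde v-v-w|\le\tau^2$. As $v$ is moderate,
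$$
\int\curl\tilde v\cdot\Phi\,dx=\int\curl(v+w)\cdot\Phi\,dx+\int(\tilde v-v-w)\cdot\curl\Phi\,dx\gtrsim\tau^{-4}.
$$
Thus $\|\curl\tilde v\|_{L^1}\ge\tau^{-1}=P/|I_+|$.

\subsection*{Step 5. The new ray}
On $I_+$ the new velocity is
$$
U_+=U+W(t,x,\lambda\varphi)+R,\qquad\|R\|_{C^2}\le\tau^6 .
$$
Let $H_+$ be its Hamiltonian. We describe a point $(t,x,k_+)$ by the variables $(s,z,\xi)$ defined by
\begin{equation}\label{scale}
\begin{gathered}
t=t_*+\tau s,\qquad(y_0,y_1,y_2)=(\tau^5\theta,\tau^3z_1,\tau^2z_2),\\
k_+=\xi_0\nabla y_0+\tau^2\xi_1\nabla y_1+\tau^3\xi_2\nabla y_2 .
\end{gathered}
\end{equation}
Note that $\theta=\lambda\varphi$. Since $dy_i=\nabla y_i\cdot(dx-\VV\,dt)$, we have
\begin{gather*}
k_+\cdot dx-H_+\,dt=\tau^5(\xi\cdot dz-\mathcal H_+\,ds),\\
\mathcal H_+:=\tau^{-4}\bigl(H_+(t,x,k_+)-\VV\cdot k_+\bigr).
\end{gather*}
So the rays of $U_+$ are the trajectories of the Hamiltonian $\mathcal H_+$.

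We take $c_*=\frac12\langle f^2\rangle$ and work for $0\le s\le P$ in a neighbourhood of fixed small radius of the trajectory of Lemma \ref{Lem.model}. There $f=f_\infty$, $|z|\lesssim1$, and $\xi_0$ is bounded above and below. For small $\tau$ this region lies in the domain of the coordinates $y$. In this step $O(\cdot)$ refers to derivatives in $(s,z,\xi)$.

By homogeneity, $\VV\cdot k_+$ is the first order Taylor polynomial of $H(t,x,k_+)$ at the point $\xi_0\nabla y_0$. So \eqref{normal} gives
$$
H(t,x,k_+)-\VV\cdot k_+=\tau^4\frac{\xi_1^2}{2\xi_0}+O(\tau^5).
$$
Since $y=O(\tau^2)$, we also get $\vk_*A^{(1)}=\tau s+O(\tau^2)$ from \eqref{normal}. Then \eqref{W} yields
\begin{equation}\label{Wcomp}
\begin{gathered}
W^{(0)}=O(\tau^6),\qquad\vk_*W^{(2)}=\tau f+O(\tau^2),\\
\vk_*W^{(1)}=\tau^2\bigl(sf-\tfrac12f^2+c_*\bigr)+O(\tau^3).
\end{gathered}
\end{equation}
In particular,
$$
W\cdot k_+=\xi_0W^{(0)}+\tau^2\xi_1W^{(1)}+\tau^3\xi_2W^{(2)}=O(\tau^4).
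$$
The Hamiltonian depends on the velocity only through its scalar product with $k_+$, and the corresponding derivative is $\vk_*+O(\tau)$. Thus $H_+-H=\vk_*W\cdot k_+$ up to an error $\lesssim\tau^5$ in $C^2_{z,\xi}$. Comparing with \eqref{modelH}, we conclude that
\begin{equation}\label{Hclose}
\|\mathcal H_+-\mathcal H\|_{C^2_{z,\xi}}\lesssim\tau .
\end{equation}
By Lemmas \ref{Lem.ode} and \ref{Lem.model}, the trajectory of $\mathcal H_+$ with the same initial point as the model one exists for $0\le s\le P$. The trajectory and its linearized propagator differ from those of the model by $\lesssim\tau$. This trajectory is the new ray. In the variables $(z,\xi)$ it satisfies $|\Psi|\lesssim1$ and $|X^{-1}|\lesssim1$.

Next, let $b\perp k_+$ solve the polarization equation of $U_+$ along the new ray. Write $b^{(1)}=\tau a_1$ and $b^{(2)}=a_2$. Orthogonality gives $b^{(0)}=-\tau^3\omega$ with $\omega$ as in \eqref{modelP}. In the following computation, $\approx$ means equality up to an error $\lesssim\tau|a|$. By \eqref{normal},
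$$
b\approx\vk_*a_2A_*,\qquad(\nabla U_+)b\approx(\nabla U)_*b-\tau^{-2}\omega W_\theta ,
$$
where $W_\theta$ is the derivative of the profile in its last argument. The expansions \eqref{Wcomp} may be differentiated in this argument. In particular, $|k_+\cdot W_\theta|\lesssim\tau^4$, so the large term $\tau^{-2}\omega W_\theta$ contributes only $\lesssim\tau^2|a|$ to the second term of \eqref{pol}. Along the new ray, $\vk_+$, $k_+/|k_+|$ and $dx/dt$ differ from $\vk_*$, $k_*/|k_*|$ and $\VV$ by $\lesssim\tau$. It follows that
$$
\frac{db^{(i)}}{dt}\approx\vk_+\tau^{-2}\omega W_\theta^{(i)}+\vk_*a_2\bigl((\MM-\nabla\VV)A\bigr)_*^{(i)},\qquad i=1,2.
$$
Using \eqref{normal} and \eqref{Wcomp}, we obtain
$$
\frac{da_1}{ds}=\frac{db^{(1)}}{dt}\approx\omega(s-f)f'+a_2,\qquad\frac{da_2}{ds}=\tau\frac{db^{(2)}}{dt}\approx\omega f' .
$$
Hence the matrix of this linear system differs by $\lesssim\tau$ from that of \eqref{modelP} on the model trajectory. By Lemma \ref{Lem.ode}, its propagator satisfies both bounds in part 3) of Lemma \ref{Lem.model} on $[0,P]$, with $2C$ in place of $C$.

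It remains to return to the original variables. The change \eqref{scale} is induced by a change of the space variable and multiplies the symplectic form by a constant. It therefore takes graphs of symmetric matrices to graphs of symmetric matrices and preserves the invertibility of $X$. Its differential, the map $a\mapsto b$ and their inverses are bounded by a fixed power of $1/\tau$. Consequently (S2)--(S4) and $|I_+|\ge1/P_+$ hold with $\gamma_+=\gamma_0/\tau$, provided that $m_+$ is large. Finally,
$$
\gamma_+|I_+|=\gamma_0P\ge(mm_+\log P)^2=(\log P_+)^2
$$
if $P_*(r)$ is large. The new stage is amplifying, and Proposition \ref{Prop.step} is proved. \qed

\subsection*{Step 6. Passage to the limit}
Choose $r_0\ge\max\{r,6\}$ with $\frac15-\frac1{r_0}\ge\beta$. The initial stage has $\UU_0=0$ and $\gamma=0$. Its interval is $I_0=[T_0,3T_0]$ in case (A) and $I_0=[-T_0,T_0]$ in case (B). Its ray is a ray of $\bar u$ that starts at the center of $\BB$ with a unit covector, and $Q_0=0$. We fix $T_0>0$ so small that $3T_0<\min\{1,\delta,\bar T\}$, the ray stays in $\BB$, and $X$ is invertible on $I_0$. These data form a stage of size $P_0$ for every sufficiently large $P_0$, and we take $P_0\ge P_*(r_0)$.

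Given the stage with number $n$ and size $P_n$, let $r_n$ be the largest integer in $[r_0,r_0+n]$ with $P_*(r_n)\le P_n$. Proposition \ref{Prop.step} with $r=r_n$ produces the next stage. Since $P_{n+1}\ge P_n^2$, we have
$$
r_n\to\infty,\qquad\sum_{j\ge n}P_j^{-1}\le2P_n^{-1}.
$$
All stages with $n\ge1$ are amplifying. By (a), the intervals $I_n$ shrink to a point $T>0$ that lies in the right half of each of them. For large $P_0$, all carriers lie in one compact subset of $\BB$.

By (b), the perturbations $\UU_n$ converge with all derivatives on $\{t\le T'\}$ for every $T'<T$. Denote the limit by $\UU=(\eta,v,q)$. By (c), the residuals $\RR(\UU_n)$ converge with all derivatives on the closed half-space $\{t\le T\}$. Their limit is smooth up to $t=T$ and equals $\RR(\UU)$ for $t<T$. We extend it across $t=T$ to a field $g_1\in C_c^\infty(\R\times\BB)$ by Borel's lemma. Then \eqref{sum} is a smooth solution on $[0,T)$ with the force $\bar g+g_1$.

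By (b), the left-hand side of \eqref{small} is at most $C/P_0$. In case (A), $\UU$ and $g_1$ vanish for $t\le T_0$. In case (B), the interval $[0,T]$ lies in the right half of $I_0$, so (c) gives $\|g_1\|_{C^r}\le2/P_0$ there. Both bounds are less than $\delta$ for large $P_0$.

Finally, $|v-v_{n+1}|\le2/P_{n+1}$ by (b). Therefore (d) gives
$$
\|\curl v(t)\|_{L^1}\ge P_n/|I_{n+1}|\ge P_n,\qquad t\in I_{n+1},\ t<T.
$$
These times fill an interval of length at least $|I_{n+1}|/2$ with right endpoint $T$. Letting $n\to\infty$, we get both assertions of \eqref{blow}. This completes the proof of Theorem \ref{Th.main}. \qed

\section{Initial boundary value problems}\label{s4}
The perturbation constructed above, including its pressure, is confined to a ball, so it is compatible with any boundary conditions. Let $\Omega$ be $\R^3$, a flat three-dimensional torus, or a smooth bounded domain in $\R^3$ with the condition $u|_{\partial\Omega}=0$. We consider forces in $C([0,T];L^2)$ and call a solution of \eqref{J} \emph{regular} on $[0,T]$ if $u,\sigma\in C^1([0,T];H^3(\Omega))$.

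Regular solutions are determined by the data and the force. Indeed, the computation that gives \eqref{energy} shows that the difference $(\tilde u,\tilde\sigma)$ of two of them satisfies
$$
\frac d{dt}\Bigl(\|\tilde u\|_{L^2}^2+\frac\eb{2\nu}\|\tilde\sigma\|_{L^2}^2\Bigr)\le2\|\nabla u\|_{L^\infty}\|\tilde u\|^2_{L^2}.
$$

\begin{corollary}\label{Cor.rest}
For all $\eb,\nu,T>0$ there is a force $g\in C_c^\infty((0,\infty)\times\Omega)$ such that \eqref{J} with $u(0)=0$ and $\sigma(0)=0$ has no regular solution on $[0,T]$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{Th.main}, case (A), to the zero solution with $\delta=T$. A regular solution on $[0,T]$ would coincide with the constructed one up to the singular time. Its vorticity would be bounded, contrary to \eqref{blow}.
\end{proof}

Case (B) shows that singular solutions occur near every smooth one.

\begin{corollary}\label{Cor.dense}
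Let $(\bar u,\bar\sigma,\bar p)$ be a smooth regular solution on $[0,T]$ with a force $\bar g$, and let $r\in\mathbb N$, $\beta\in(0,\frac15)$ and $\delta>0$. There are smooth compactly supported changes of the data, of size at most $\delta$ in $C^\beta$, and of the force, of size at most $\delta$ in $C^r([0,T]\times\Omega)$, after which the problem has a local regular solution but no regular solution on $[0,T]$.
\end{corollary}
\begin{proof}
We argue as before, using case (B) of Theorem \ref{Th.main}. To keep $g_1$ small after the singular time $T_1$, we extend it from $[0,T_1]$ by Seeley's operator \cite{See}. This linear operator acts in $t$ only and is bounded in every $C^j$, with norm depending only on $j$ and on a lower bound for $T_1$. In Step 6 we have $T_1\ge T_0/2$, because $d\le|I|/4$ in Step 2. As $T_0$ is fixed before $P_0$, the extension is small in $C^r$ for large $P_0$.
\end{proof}

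\section{Generalizations and concluding remarks}\label{s5}

\subsection{General memory kernels}
For $\sigma(0)=0$, system \eqref{J} is the case $K(s)=\frac\nu\eb e^{-s/\eb}$ of the equation
\begin{equation}\label{mem}
\Dt u+(u\cdot\nabla)u+\nabla p=\int_0^tK(t-s)\Delta u(s)\,ds+g,\quad\divv u=0 .
\end{equation}
The exponential form of the kernel is not needed for blow up.

\begin{proposition}
Let $K\in C^\infty([0,\infty))$ with $K(0)>0$. For every ball $\BB\subset\R^3$, $\beta\in(0,\frac15)$ and $\delta>0$ there are $T\in(0,\delta)$, a force $g\in C_c^\infty((0,\infty)\times\BB)$ and a smooth solution of \eqref{mem} on $[0,T)$, supported in $\BB$, such that $u(0)=0$, $\|u(t)\|_{C^\beta}\le\delta$ and \eqref{blow} holds.
\end{proposition}
\begin{proof}
By scaling, $K(0)=1$. We follow case (A) with $\bar u=0$ and replace the second relation in \eqref{rel} by $\eta=K*v$, where the convolution is in time. This relation is also preserved by mollification. Apart from that, it enters the proof only through the definition of $\zeta$ and $w$ in Step 3. With $J=r+3$ we now put
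$$
\phi=\tau\lambda^{-J-1}\curl\bigl[\Xi(t,x,\lambda\varphi)\bigr],\qquad\Xi=-\frac{k\times\partial_\theta^{-J-1}Y}{(-H)^J|k|^2},
$$
and take $w=\Dt^J\phi$, $\zeta=K*w$. After the cut-off in time, integration by parts gives
$$
\zeta=\zeta_0+K^{(J)}*\phi,\qquad\zeta_0=\sum_{j=0}^{J-1}K^{(j)}(0)\,\Dt^{J-1-j}\phi .
$$
The term $K^{(J)}*\phi$ is $\lesssim\lambda^{-1}$ in $C^{r+2}$. It does not enter the velocity and adds only $\lesssim\tau^5$ to the residual in $C^r$. The fields $\zeta_0$ and $w$ have profiles $\tau\lambda^{-1}Z$ and $\tau V$ with zero mean, and
$$
V=Y+\lambda^{-1}\mathcal A_1Y=-HZ_\theta+\lambda^{-1}\bigl(\Dt Z-K'(0)Z\bigr)+\lambda^{-2}\mathcal A_2Y,
$$
where $\mathcal A_1Y$ and $\mathcal A_2Y$ are linear expressions of the kind allowed in $\mathcal E_\tau$. Hence \eqref{kV} and \eqref{E} hold, with the term $1-\vk$ in \eqref{L} replaced by $-K'(0)(1-\vk)$. This term is still bounded by a constant, so $\Lambda^{\pm1}$ remain moderate. No other property of $c$ was used in the remaining steps.
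\end{proof}

\subsection{The planar case}
Consider \eqref{J} on the two-dimensional torus with $\eb=\nu=1$ and $\sigma(0)=0$. Then $\sigma=\nabla\eta+\nabla\eta^T$ with $\Dt\eta+\eta=u$, and the inertial term is orthogonal to $\Delta u$. This gives the second identity
$$
\frac12\frac d{dt}\bigl(\|\nabla u\|_{L^2}^2+\|\Delta\eta\|^2_{L^2}\bigr)+\|\Delta\eta\|_{L^2}^2=(\nabla g,\nabla u).
$$
So a singularity of type \eqref{blow} cannot occur there with a smooth force. Our proof needs the third dimension in \eqref{nondeg}, where the vectors $k$, $A$ and $B$ are linearly independent. The identity does not control $\|\nabla u\|_{L^\infty}$, and we do not know whether large planar solutions stay smooth.

\subsection{The role of the force}
The force starts each wave at a very small amplitude, absorbs the truncation and smoothing errors, and balances the mean stress \eqref{mean}. Removing it by the method of \cite{ABC2} would require solving the linearized equations around a stage with a loss much smaller than the amplification $e^{\gamma|I|}$. For the Euler equations this is done through a coercive boundary value problem for the displacement of particles. We do not have a substitute for that argument in the case of \eqref{J}, and blow up for $g=0$ remains open.

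\end{document}
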